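\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{Fact}{Fact}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\e{{\mathbf e}}
\def\G{{\mathcal G}}
\def\gen{{\mathcal L}}

\begin{document}

\title[Delocalization of a tagged hard disk]{Momentum fluctuations and delocalization of a tagged hard disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tagged particle is followed in the infinite Newtonian gas of hard disks, in an arbitrary equilibrium state. We prove that it is not localized at any density. At most times $t$ its displacement exceeds $(\log t)^{1/2-\varepsilon}$ with probability close to one, and its mean square displacement, averaged over $[0,T]$, is at least $c\log T$. In particular, the arrested state predicted by mode coupling theory does not occur in this system.
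\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Whether a particle can be held in place forever by its neighbors is one of the simplest questions about a mechanical system, and it has been answered in few cases. On the line, a tagged particle among identical elastic points converges to Brownian motion (\cite{H65}, \cite{Sp69}), and the same was recently proved for the Toda lattice (\cite{AN26}). Both systems are integrable. For hard spheres in higher dimensions, a Brownian limit is known when the density tends to zero (\cite{BGS16}). Self-diffusion is also known to be positive at fixed density if free flight is replaced by Brownian motion (\cite{O98}). For Newtonian hard disks at a fixed density, however small, we know of no published proof even that the mean square displacement is unbounded.

In the physics literature this is the question of the \emph{ideal glass transition}. Mode coupling theory predicts that above a critical packing fraction a hard disk is localized: its mean square displacement has a finite limit, and the characteristic function of its displacement has a nonzero limit (\cite{B07}). Simulations and experiments (\cite{FS15}, \cite{Sh16}, \cite{I17}, \cite{V17}) indicate instead that in the plane long waves carry the particle away together with its cage. The effect is attributed to the Mermin--Wagner mechanism. Its usual explanation assumes that the system is an elastic medium; the lack of a firmer foundation is discussed in \cite{T17}.

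The static side of this mechanism is well understood. Following Mermin \cite{M68}, Richthammer proved that all Gibbs states of hard disks are translation invariant (\cite{R07}), and that positions in a box of size $n$ fluctuate by at least $c\sqrt{\log n}$ (\cite{R16}, see also \cite{FR21}). These theorems concern one configuration and do not decide the dynamical question. The long waves could be frozen in time, each disk rattling forever around a position that varies only from sample to sample.

The following heuristics suggests why they cannot be frozen. The mean velocity of the disks within distance $\ell$ of the tagged one has order $1/\ell$. By conservation of momentum it persists for a time of order $\ell$, and by Galilean invariance the tagged disk shares it. So each dyadic scale $\ell\le t$ contributes a displacement of order one, and there are about $\log t$ such scales.

We turn this picture into a proof for the deterministic gas, with no assumption of ergodicity, elasticity or decay of correlations. The main difficulty is that the boost of a region acts as a symmetry only until signals arrive from its boundary, and a row of nearly touching disks transmits a signal almost instantly. We show that up to time $t$ signals nevertheless travel at most $t(\log t)^{1/2+\varepsilon}$, at every density.

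Several ingredients have predecessors. Propagation bounds of the form $t\log^\alpha t$ are known for anharmonic lattices (\cite{MPPT78}, \cite{BCDM07}), where the forces are smooth. Our proof of such a bound starts from the short time clusters of Sinai \cite{S74} and follows disagreements in the spirit of \cite{BM94}. Galilean invariance was used to obtain mixing properties of quantum systems by Narnhofer and Thirring \cite{NT90}. Testing a velocity against slowly varying observables is the idea behind the inequalities of Bogoliubov (cf. \cite{M68}) and Mazur \cite{Ma69}, and behind the resolvent bounds of \cite{LRY05}.

Subsections 2.1 and 2.2 give the model and the results. Subsection 2.3 states three tools and outlines how they are combined. The tools are proved in Section 3 and the main theorems in Section 4. Section 5 says what is left open, and the appendix contains two elementary lemmas.

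\section{The Model. Main results. Methods}

\subsection{The Model}

\subsubsection{Equilibrium states}
A configuration is a collection $\omega=\{(q_i,v_i)\}$ of centers and velocities in $\R^2\times\R^2$ with $|q_i-q_j|\ge1$ for $i\ne j$. We write $\omega-x$ for the configuration with centers $q_i-x$, and $B(x,r)$ for the open ball. A disk lies in a set if its center does.

A probability measure $\Prob$ is a \emph{Gibbs state} of activity $z>0$ if the following holds for every bounded Borel set $\Lambda$. Given the disks outside $\Lambda$, the centers in $\Lambda$ form a Poisson process of intensity $z$ conditioned on the hard core constraint, and their velocities are independent standard Gaussian vectors. Other masses, diameters and temperatures reduce to this case by scaling. The $n$-point correlation functions of the centers are at most $z^n$.

By a \emph{motion} we mean an evolution by free flight and elastic collisions in which no disk has two collisions at once, and each bounded region of space-time meets finitely many disks and collisions. We use two known results.

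\begin{Fact}[\cite{R07}]
Every Gibbs state of hard disks in the plane is translation invariant.
\end{Fact}

\begin{Fact}[\cite{A76}]
For every Gibbs state $\Prob$ the dynamics exists almost surely. It is a measurable flow $T_t$ whose orbits are motions, and it preserves $\Prob$ and commutes with translations.
\end{Fact}

From now on $z$ and $\Prob$ are arbitrary and fixed, and $\rho>0$ is the density. The constants $c,C>0$ may change from line to line. They depend only on $\Prob$ and on the exponent $\varepsilon$ below.

\subsubsection{The tagged disk}
The gas seen from a typical disk is described by the Palm measure $\Prob_0$, defined by
\begin{equation}\label{palm}
\E\sum_i g(q_i,\omega-q_i)=\rho\int \E_0\, g(x,\omega)\,dx .
\end{equation}
Under $\Prob_0$ there is a disk at the origin, with velocity $v_0$. Given the centers, all velocities are still independent standard Gaussians. The hard core and \eqref{palm} give, for $g\ge0$,
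\begin{equation}\label{compare}
\E_0\, g\le C\,\E\max_{i:\,|q_i|\le1} g(\omega-q_i).
\end{equation}

Let $X(t)$ be the position at time $t$ of the disk started at the origin, and put $\theta_t\omega=T_t\omega-X(t)$. The flow $\theta_t$ preserves $\Prob_0$. Indeed, take $\psi$ with $\int\psi=1$ and compute $\E\sum_i\psi(q_i(t))g(T_t\omega-q_i(t))$ by \eqref{palm}, once at time $t$ and once at time $0$. The two answers are $\rho\E_0g$ and $\rho\E_0\,g\circ\theta_t$.

We denote by $\gen$ the skew-adjoint generator of $\theta_t$ on $L^2(\Prob_0)$, and by $\|\cdot\|_p$ the norm of $L^p(\Prob_0)$. Since $X(t)=\int_0^tv_0\circ\theta_s\,ds$, we have $\|X(t)\|_p\le |t|\,\|v_0\|_p$.

\subsection{Main results}

The self-intermediate scattering function is
\[
F(k,t)=\E_0\, e^{ik\cdot X(t)},\qquad k\in\R^2 .
\]
In an ideal glass it would have a nonzero limit as $t\to\infty$.

\begin{theorem}\label{main}
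For every Gibbs state of any activity and every $\varepsilon>0$, all large $T$ and all $0<|k|\le\sqrt{\log T}$ satisfy
\[
\frac1T\int_0^T|F(k,t)|^2\,dt\le\frac{C}{|k|\,(\log T)^{1/2-\varepsilon}} .
\]
\end{theorem}

\begin{corollary}\label{escape}
For every $\varepsilon\in(0,1/2)$ and all large $T$,
\[
\frac1T\int_0^T\sup_{x\in\R^2}\Prob_0\Bigl(|X(t)-x|\le(\log T)^{1/2-\varepsilon}\Bigr)\,dt\le C(\log T)^{-\varepsilon/4}.
\]
In particular, almost surely no disk of the gas has a bounded trajectory.
\end{corollary}

For the second moment there is no loss in the exponent.

\begin{theorem}\label{msd}
For every Gibbs state of any activity and all large $T$,
\[
\frac1T\int_0^T\E_0|X(t)|^2\,dt\ge c\log T .
\]
\end{theorem}

\subsection{Methods}

\subsubsection{Propagation of disturbances}
Fix $\varepsilon>0$ and put
\[
r(\tau)=\tau(\log\tau)^{1/2+\varepsilon}.
\]

\begin{theorem}[Propagation Theorem]\label{cone}
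For every large $\tau$ there is a set $\G_\tau$ of configurations with the following properties, where $r=r(\tau)$.
\begin{enumerate}
\item[(i)] $\Prob_0(\omega-x\notin\G_\tau)\le\tau^{-200}$ for every $x\in\R^2$.
\item[(ii)] If $\omega\in\G_\tau$, a disk started at the origin stays in $B(0,r/2)$ for $|t|\le\tau$.
\item[(iii)] Let $\omega,\omega'\in\G_\tau$ and $|b|\le1$. Suppose that inside $B(0,r)$ the configuration $\omega'$ arises from $\omega$ by adding $b$ to every velocity. If a disk of either motion lies in $B(0,r/2)$ at a time $|t|\le\tau$, then it started in $B(0,r)$, and its two trajectories satisfy $q'(s)=q(s)+bs$ for $s$ between $0$ and $t$.
\end{enumerate}
\end{theorem}

\subsubsection{Local momentum}
Fix a unit vector $\e$; no constant will depend on it. Put $Y(t)=\e\cdot X(t)$ and
\[
M(\psi)=\sum_i\psi(q_i)\,\e\cdot v_i,\qquad \psi\in C_c^\infty(\R^2).
\]
Fix a smooth $\varphi$ with $0\le\varphi\le1$, equal to $1$ on $B(0,1)$ and to $0$ outside $B(0,2)$. The momentum around the tagged disk on the scale $2^j$, and its average over a unit of time, are
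\[
Q_j=M\bigl(\varphi(2^{-j}\,\cdot)\bigr),\qquad \widetilde Q_j=\int_0^1Q_j\circ\theta_s\,ds .
\]
Given the centers, $Q_j$ is centered Gaussian with variance at most $C4^j$. By Jensen's inequality,
\begin{equation}\label{gauss}
\E_0\exp\bigl(c\,4^{-j}\widetilde Q_j^{\,2}\bigr)\le2 .
\end{equation}

The first proposition expresses Galilean invariance.

\begin{proposition}\label{boost}
Let $\tau$ be large, $r(\tau)\le2^j\le\tau^2$ and $|s|,|t|\le\tau$. Let $H\in C^2(\R;\mathbb C)$, with $|H(0)|$, $\sup|H'|$ and $\sup|H''|$ at most $\tau$. Then $\Delta=Y(t)-Y(s)$ satisfies
\[
\bigl|\E_0[Q_jH(\Delta)]-(t-s)\,\E_0H'(\Delta)\bigr|\le\tau^{-10}.
\]
The same holds with $\widetilde Q_j$ in place of $Q_j$ if $|s|,|t|\le\tau-1$.
\end{proposition}

The second expresses conservation of momentum. Here $H^4$ is the usual Sobolev space.

\begin{proposition}\label{slow}
For every $\psi\in C_c^\infty(\R^2)$,
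\[
\|M(\psi)\circ\theta_1-M(\psi)\|_2\le C\|\nabla\psi\|_{H^4}.
\]
\end{proposition}

Note that $\gen\widetilde Q_j=Q_j\circ\theta_1-Q_j$. The gradients of the functions $\varphi(2^{-j}\cdot)$, $j\ge0$, live on disjoint annuli. Their $H^4$ norms are bounded \emph{because the dimension is two}. Hence, for every finite set $I$ of nonnegative integers,
\begin{equation}\label{dirichlet}
\Bigl\|\gen\sum_{j\in I}\widetilde Q_j\Bigr\|_2^2\le C|I| .
\end{equation}

\subsubsection{Sketch of proof of the main result}
\begin{enumerate}
\item Write $F(k,\cdot)$ as the Fourier transform of a probability measure. It suffices to bound the mass $\alpha$ of an interval of length $2/T$, say the one around zero.
\item Average $e^{ik\cdot X(t)}$ over a time $2^m\le T/2$. Let $J_m$ be the angular velocity of this average, multiplied by its squared modulus.
\item A boost changes the angular velocity by a known amount. By Proposition \ref{boost}, the correlation of $J_m$ with the momentum on a scale slightly larger than $2^m$ is therefore at least of order $|k|\alpha$, up to summable errors. Summing over $m$ gives $|k|\alpha\log T$.
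\item On the other hand, $J_m-J_{m+1}$ is a time derivative plus a term controlled by the spectral mass at frequencies near $2^{-m}$. The derivative is handled by \eqref{dirichlet}, and the masses are summable in $m$. The same sum is thus at most $(\log T)^{1/2+\varepsilon}$.
\end{enumerate}

\section{Proof of the Propagation Theorem and of related results}

\subsection{Chains}

We compare the gas with finite systems. A \emph{container} $D$ is a finite intersection of open balls from which finitely many closed balls have been removed. Let $\Prob_D$ be the law of the Poisson process of intensity $z$ in $D$, conditioned on the hard core and given Gaussian velocities. We let the centers reflect specularly at the wall $\partial D$. For each number of disks this is a billiard in a bounded domain with piecewise smooth boundary. So the motion exists almost surely and preserves $\Prob_D$ (\cite{CFS82}, Chapter 6).

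A \emph{system} is a container with its measure $\Prob_D$, or the infinite gas with $\Prob$, run forward or backward in time. Every system is stationary and has correlation functions at most $z^n$. It also has the following Markov property.
\begin{itemize}
\item[(M)] Let $B_1,\dots,B_J$ be balls at mutual distances greater than $1$. Given the disks outside their union, the configurations in the $B_j$ are independent with laws $\Prob_{D_j}$. The container $D_j$ is the part of $B_j$ that belongs to the domain of the system and is at distance greater than $1$ from the given centers.
\end{itemize}

\begin{lemma}\label{speed}
Let $R,u\ge1$ and let $B$ be a ball of radius $R$. In every system, the probability that at some time in $[0,R]$ a disk in $B$ has speed above $u$ is at most $CR^3e^{-u^2/4}$.
\end{lemma}

Choose $\eta\in(0,1/2]$ with $z\pi((1+\eta)^2-1)\le 1/e$. For a parameter $u\ge1$, to be fixed later, use the time step $h=\eta/(4u)$.

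\begin{definition}
A \emph{chain} of a motion is a finite sequence $(x_l,n_l)\in\R^2\times\Z$ in which every step is of one of two kinds:
\begin{itemize}
\item $n_{l+1}=n_l+1$ and $|x_{l+1}-x_l|\le2$;
\item $n_{l+1}=n_l$, and $x_l,x_{l+1}$ are the centers of two disks at time $n_lh$, at distance at most $1+\eta$.
\end{itemize}
The $n_l$ are its \emph{times}. Its \emph{span} is the distance between its first and last points, and its \emph{duration} is the number of steps of the first kind.
\end{definition}

A disagreement between two motions travels along a chain. It is essential that the chain can be found in whichever of the two motions we choose.

\begin{lemma}\label{disagree}
Consider two motions that have the same walls in $B=B(y,R)$, coincide in $B$ at time $0$, and have speeds at most $2u$ in $B$ during $[0,t]$. Let $10\le s<R$. Suppose that a disk of either motion lies in $B(y,R-s)$ at time $t$, and is not a disk started in $B$ whose two trajectories agree on $[0,t]$. Then the first motion has a chain in $B$ with times in $[0,t/h]$ and span at least $s-5$.
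\end{lemma}

Lemmas \ref{speed} and \ref{disagree} are proved in the appendix.

Let $p(R,w)$ be the supremum, over all systems and all $y$, of the probability that there is a chain in $B(y,10R)$ with times in $[0,R/w]$ and span at least $R$. The next lemma gives a crude bound on $p$ and a way of improving it.

\begin{lemma}\label{renorm}
\begin{enumerate}
\item[(a)] If $10\le w\le R$, then $p(R,w)\le CR^3e^{-w/5}$.
\item[(b)] Let $w\ge1$ and $100\le r_1<\dots<r_J\le R/1000$, with $r_{j+1}\ge10r_j$. Then, with $\delta=CR^3e^{-u^2/4}$,
\[
p(R,1000w)\le\delta+CR^3\prod_{j=1}^J C\bigl(p(r_j,w)+\delta\bigr).
\]
\end{enumerate}
The constants do not depend on $u$.
\end{lemma}

\begin{proof}
(a) Erase the loops that the chain makes at each fixed time. It still has at least $R/2$ steps. At most $R/w$ are of the first kind, and there are at most $2R/w$ possible times. So at one of these times the chain makes at least $w/4-1/2\ge w/5$ steps through distinct disks. By the bound on the correlation functions and the choice of $\eta$, the expected number of such paths with $m$ steps starting in $B(y,10R)$ is at most $CR^2e^{-m}$. Summing over the times gives (a).

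(b) By Lemma \ref{speed}, we may assume at a cost $\delta$ that all speeds in $B(y,20R)$ are at most $u$ during $[0,20R]$. Take a chain counted by $p(R,1000w)$, and let $\mathbf n$ be the unit vector from its first point towards its last. The function
\[
l\mapsto \mathbf n\cdot x_l-500w\,n_l
\]
gains at least $R/2$ from the first index to the last. Delete the terms before an index where it is minimal, and renumber. The remaining chain has span at least $R/2$, and
\begin{equation}\label{ahead}
n_l-n_0\le\frac{|x_l-x_0|}{500w}\qquad\text{for all }l .
\end{equation}
There are at most $CR^3$ choices of $n_0$ and of a point $y_0\in\Z^2$ within distance $1$ of $x_0$. Fix them. By stationarity we may take $n_0=0$, retaining the information that speeds in $B(y_0,R)$ are at most $u$ during $[0,R]$.

On the circle of radius $100r_j$ about $y_0$ fix an $r_j/2$-dense set of at most $C$ points. The chain comes within $r_j$ of one of them, say $y_j$, and afterwards leaves $B(y_j,3r_j)$. It therefore contains a chain $\gamma_j$ in $B(y_j,4r_j)$ of span at least $r_j$. By \eqref{ahead}, the times of $\gamma_j$ lie in $[0,r_j/w]$. Fix one of the at most $C^J$ choices of $y_1,\dots,y_J$.

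The balls $B_j=B(y_j,10r_j)$ are at mutual distances greater than $1$. Let $\omega_j$ be the motion in the container $D_j$ of (M), started from the initial data in $B_j$. We claim that for every $j$ the following event $A_j$ occurs: either $\omega_j$ has a speed above $u$ during $[0,R]$, or $\omega_j$ has a chain in $B_j$ with times in $[0,r_j/w]$ and span at least $r_j$.

Suppose that the speeds of $\omega_j$ are at most $u$. If $\omega_j$ agrees with the original motion in $B(y_j,4r_j)$ up to time $hr_j/w$, then $\gamma_j$ is a chain of $\omega_j$. If not, apply Lemma \ref{disagree} in $B(y_j,9r_j)$, where the walls are the same, with $\omega_j$ as the first motion. It gives a chain of $\omega_j$ with span at least $5r_j-5$. This proves the claim.

Given the disks outside the balls, $A_j$ depends only on the initial data in $B_j$. By (M) the $A_j$ are conditionally independent, and each has conditional probability at most $p(r_j,w)+\delta$.
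\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Fix an integer $m>3/\varepsilon$, and for $0\le i\le m$ set
\[
L=(\log\tau)^{1/m},\quad u^2=L^{m+2},\quad w_i=1000^iL^2,\quad I_i=\bigl[e^{4^iL},e^{2\cdot4^iL}\bigr].
\]
We show by induction that there are $c_i\in(0,1]$ such that, for large $\tau$,
\begin{equation}\label{induct}
p(R,w_i)\le\exp(-c_iL^{i+1})\qquad\text{for all }R\in I_i .
\end{equation}
For $i=0$ this follows from Lemma \ref{renorm}(a). Let $i<m$ and $R\in I_{i+1}$. Apply Lemma \ref{renorm}(b) with $J=\lfloor L/3\rfloor$ and $r_j=10^{j-1}e^{4^iL}\in I_i$. Since $\delta\le\exp(-L^{m+1})$, we get
\[
p(R,w_{i+1})\le e^{-L^{m+1}}+CR^3\bigl(2Ce^{-c_iL^{i+1}}\bigr)^{J}.
\]
As $\log R\le CL$, this is at most $\exp(-c_{i+1}L^{i+2})$, which proves \eqref{induct}.

Now take $R=e^{4^mL}\le\tau$ and $w=w_m$. Both $p(R,w)$ and $e^{-u^2/4}$ decay faster than any power of $\tau$. Moreover,
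\begin{equation}\label{slower}
u\le w/h\le C(\log\tau)^{1/2+3/m}=o(r/\tau).
\end{equation}
Let $\G_\tau$ consist of those $\omega$ whose motion exists and, both forward and backward in time, has these two properties in $B(0,2r)$ up to time $\tau$:
\begin{itemize}
\item no speed exceeds $u$;
\item no chain has span at least $R$ and duration at most $R/w$.
\end{itemize}
Lemma \ref{speed} and a union bound over the starting time and place of the chain show that these properties fail with $\Prob$-probability smaller than any power of $\tau$. This remains true for the ball $B(x,2r+1)$, so \eqref{compare} gives (i). Property (ii) follows from \eqref{slower}.

For (iii) we may take $t\ge0$. The trajectories $q_i'(s)-bs$ form a motion. It coincides with $\omega$ in $B(0,r)$ at time $0$, and its speeds there are at most $u+1\le2u$. Suppose that (iii) fails. Since $r/2+\tau\le 2r/3$, Lemma \ref{disagree} with $s=r/3$ gives a chain of $\omega$ with span at least $r/4$ and duration at most $\tau/h$. Cut from it consecutive pieces with span in $[R,R+2]$. There are at least $r/(8R)$ of them, so one has duration at most $8R\tau/(hr)$. By \eqref{slower} this is less than $R/w$, contradicting $\omega\in\G_\tau$.
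\end{proof}

\subsection{Boosts and conservation of momentum}

\begin{proof}[Proof of Proposition \ref{boost}]
Let $a=\tau^{-20}$, and obtain $\omega^a$ from $\omega$ by adding $a\varphi(2^{-j}q_i)\e$ to each $v_i$. The law of $\omega^a$ has, with respect to $\Prob_0$, the density
\[
\mathcal E=\exp\bigl(aQ_j-a^2S/2\bigr),\qquad S=\sum_i\varphi(2^{-j}q_i)^2\le C\tau^4 .
\]
Conditioning on the centers gives $\|\mathcal E\|_2\le2$ and $\|\mathcal E-1-aQ_j\|_2\le Ca^2\tau^4$. By the Cauchy--Schwarz inequality, both $\omega$ and $\omega^a$ lie in $\G_\tau$ outside an event of probability $3\tau^{-100}$. When they do, Theorem \ref{cone} gives $\Delta(\omega^a)=\Delta(\omega)+a(t-s)$.

We have $\|H(\Delta+y)\|_4\le C\tau^2$ for $|y|\le1$, and hence also $\|H(\Delta(\omega^a))\|_2\le C\tau^2$. Therefore
\[
\E_0[\mathcal EH(\Delta)]=\E_0H(\Delta(\omega^a))=\E_0H\bigl(\Delta+a(t-s)\bigr)+O(\tau^{-48}).
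\]
Expanding both ends in $a$ yields
\[
a\,\E_0[Q_jH(\Delta)]=a(t-s)\,\E_0H'(\Delta)+O(a^2\tau^6+\tau^{-48}).
\]
Division by $a$ proves the first assertion. For the second, apply the first at the times $s-s'$ and $t-s'$, use stationarity, and integrate over $s'\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{slow}]
\emph{Step 1: reversing one velocity.} Let $\omega^*$ be $\omega$ with $v_0$ replaced by $-v_0$. It has law $\Prob_0$ as well. For distant $x\in\Z^2$ apply Theorem \ref{cone} to $\omega-x$ and $\omega^*-x$, with $b=0$ and $\tau=|x|^{1/2}$. It follows that during $[0,1]$ the two motions coincide outside a random ball $B(0,\varrho)$, where $\Prob_0(\varrho>s)\le Cs^{-98}$. So the signed measure
\[
\nu=\sum_i\e\cdot v_i(1)\,\delta_{q_i(1)}-\sum_i\e\cdot v_i^*(1)\,\delta_{q_i^*(1)}
\]
is carried by $B(0,\varrho)$.

Its total mass is $2\,\e\cdot v_0$. To see this, take a test function $g$ equal to $1$ on $B(0,\varrho+2)$. By conservation of momentum, $M(g)\circ T_t$ changes only through the flight of disks outside that ball and through collisions involving them. These are the same in both motions, so the difference of the two values of $M(g)\circ T_t$ is constant.

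By \eqref{compare} and stationarity, $\|\sum_{|q_i(1)|\le s}|v_i(1)|\|_4\le Cs^2$ for $s\ge1$. Splitting according to the integer part of $\varrho$ and using H\"older's inequality, we get
\begin{equation}\label{moment}
\E_0\Bigl[|v_0|\int|y|^2\,|\nu|(dy)\Bigr]\le C .
\end{equation}

\emph{Step 2: a fixed test function.} Put $\Gamma(y)=\int\psi(x)\psi(x+y)\,dx$. By \eqref{palm} and the symmetry $\omega\mapsto\omega^*$,
\begin{align*}
\E\bigl[M(\psi)\,(M(\psi)\circ T_1)\bigr]&=\rho\,\E_0\Bigl[\e\cdot v_0\sum_i\Gamma(q_i(1))\,\e\cdot v_i(1)\Bigr]\\
&=\frac\rho2\,\E_0\Bigl[\e\cdot v_0\int\Gamma\,d\nu\Bigr].
\end{align*}
Also $\E M(\psi)^2=\rho\Gamma(0)=\frac\rho2\E_0[\e\cdot v_0\,\Gamma(0)\nu(\R^2)]$. Since
\[
0\le\Gamma(0)-\Gamma(y)\le\tfrac12|y|^2\|\nabla\psi\|_{L^2}^2,
\]
the bound \eqref{moment} gives
\begin{equation}\label{euler}
\E\bigl(M(\psi)\circ T_1-M(\psi)\bigr)^2=\rho\,\E_0\Bigl[\e\cdot v_0\int(\Gamma(0)-\Gamma)\,d\nu\Bigr]\le C\|\nabla\psi\|_{L^2}^2 .
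\end{equation}

\emph{Step 3: following the tagged disk.} Write $\psi_x=\psi(\cdot-x)$. Apply \eqref{euler} to the derivatives of $\psi_x$ of order at most two. The Sobolev inequality in the variable $x$ yields
\[
\E\sup_{|x|\le1}\bigl(M(\psi_x)\circ T_1-M(\psi_x)\bigr)^2\le C\|\nabla\psi\|_{H^2}^2 .
\]
By \eqref{compare}, $\|M(\psi)\circ T_1-M(\psi)\|_2\le C\|\nabla\psi\|_{H^2}$. It remains to estimate
\[
M(\psi)\circ\theta_1-M(\psi)\circ T_1=\bigl(M(\psi)-M(\psi_{X(-1)})\bigr)\circ\theta_1 .
\]
Given the centers, $\partial_x^\beta M(\psi_x)$ is centered Gaussian with variance
\[
\sum_i|\partial^\beta\psi(q_i-x)|^2\le C\|\partial^\beta\psi\|_{H^2}^2,
\]
by the hard core and the Sobolev inequality. Using this for $1\le|\beta|\le3$, and the Sobolev inequality again, we find that $N_s=\sup_{|x|\le s}|\nabla_xM(\psi_x)|$ satisfies $\|N_s\|_4\le Cs\|\nabla\psi\|_{H^4}$ for $s\ge1$. Hence
\[
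\|M(\psi)-M(\psi_{X(-1)})\|_2^2\le\sum_{s=1}^\infty s^2\|N_s\|_4^2\,\Prob_0\bigl(|X(-1)|\ge s-1\bigr)^{1/2}.
\]
This is at most $C\|\nabla\psi\|_{H^4}^2$, because $X(-1)$ has all moments.
\end{proof}

\section{Proof of Theorems 1 and 2}

\begin{proof}[Proof of Theorem \ref{main}]
Write $k=\kappa\e$ with $\kappa=|k|$, and fix $\lambda\in\R$. The operators
\[
U_tg=e^{i(\kappa Y(t)-\lambda t)}\,g\circ\theta_t
\]
form a strongly continuous unitary group $e^{itA}$ on $L^2(\Prob_0)$. Let $\sigma$ be the spectral measure of $A$ in the constant function $1$, so that
\[
\int e^{i\xi t}\sigma(d\xi)=e^{-i\lambda t}F(k,t).
\]
We estimate $\alpha=\sigma([-1/T,1/T])$, with constants independent of $\kappa$ and $\lambda$.

\emph{Step 1: time averages.} Let $\zeta$ be a smooth even probability density supported in $[-1,1]$. Put $\chi(x)=\int\zeta(t)e^{ixt}dt$ and $\zeta_m(t)=2^{-m}\zeta(2^{-m}t)$, and define
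\[
f_m=\chi(2^mA)1=\int\zeta_m(t)\,U_t1\,dt .
\]
Then $Af_m=i\int\zeta_m'(t)\,U_t1\,dt$. Since $|U_t1|=1$, we have the pointwise bounds $|f_m|\le1$ and $|Af_m|\le C2^{-m}$. The numbers
\[
d_m=\int\min\bigl(|2^m\xi|,|2^m\xi|^{-1}\bigr)\,\sigma(d\xi)
\]
satisfy $\sum_md_m\le4$. As $\chi$ is a Schwartz function, the spectral theorem gives
\[
\|f_m-f_{m+1}\|_2+2^m\|Af_m\|_2+2^m\|Af_{m+1}\|_2\le C\sqrt{d_m}.
\]

Introduce
\begin{gather*}
J_m=\operatorname{Re}\bigl(\overline{f_m}\,Af_m\bigr),\qquad
\Theta_m=\operatorname{Im}\bigl(\overline{f_{m+1}}\,(f_m-f_{m+1})\bigr),\\
R_m=\operatorname{Re}\bigl(\overline{(f_m-f_{m+1})}\,A(f_m+f_{m+1})\bigr).
\end{gather*}
The bounds above imply
\begin{equation}\label{sizes}
\begin{gathered}
\|J_m\|_2\le C2^{-m}\sqrt{d_m},\qquad\|\Theta_m\|_2\le C\sqrt{d_m},\\
\|R_m\|_1\le C2^{-m}d_m,\qquad\|R_m\|_\infty\le C2^{-m}.
\end{gathered}
\end{equation}
For bounded $f,g$ in the domain of $A$, differentiation of $(\bar fg)\circ\theta_t=\overline{U_tf}\,U_tg$ in $L^2$ gives $\gen(\bar fg)=i(\bar fAg-\overline{Af}\,g)$. Take $f=f_{m+1}$, $g=f_m$ and imaginary parts. The result is
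\begin{equation}\label{telescope}
J_m-J_{m+1}=R_m+\gen\Theta_m .
\end{equation}

Let $n=\lfloor\log_2T\rfloor-1$, and let $W$ be the least integer with $2^W\ge n^{1/2+2\varepsilon}$. We bound from both sides the sum
\[
\Sigma=\sum_{n/2\le m\le n}\E_0\bigl[\widetilde Q_{m+W}\,J_m\bigr].
\]

\emph{Step 2: the lower bound.} For large $T$, Proposition \ref{boost} applies with $\tau=2^{m+1}$, $j=m+W$ and $H(y)=e^{i\kappa y}$. For $|s|,|t|\le2^m$ it gives
\[
\E_0\bigl[\widetilde Q_j\,\overline{U_s1}\,U_t1\bigr]=i\kappa(t-s)\int e^{i\xi(t-s)}\sigma(d\xi)+O(2^{-10m}).
\]
We integrate this against $i\zeta_m(s)\zeta_m'(t)$. Observe that
\[
\iint i\zeta_m(s)\zeta_m'(t)e^{i\xi(t-s)}\,ds\,dt=\xi\,\chi(2^m\xi)^2,
\]
and that the factor $i(t-s)$ differentiates this expression in $\xi$. Thus
\[
\E_0\bigl[\widetilde Q_jJ_m\bigr]=\kappa\int\Phi(2^m\xi)\,\sigma(d\xi)+O(2^{-10m}),
\]
where $\Phi(x)=\chi(x)^2+2x\chi(x)\chi'(x)$. We have $\chi(x)^2\ge1/2$ for $|x|\le1/2$, and $|x\chi(x)\chi'(x)|\le C\min(|x|,|x|^{-1})$. Since $2^m\le T/2$, the integral is at least $\alpha/2-Cd_m$. Summing over $m$,
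\begin{equation}\label{lower}
\Sigma\ge\kappa n\alpha/4-C\kappa-C .
\end{equation}

\emph{Step 3: the upper bound.} By \eqref{telescope} and the skew-adjointness of $\gen$,
\[
\E_0[\widetilde Q_jJ_m]=\E_0[\widetilde Q_jJ_j]+\sum_{l=m}^{j-1}\E_0[\widetilde Q_jR_l]-\sum_{l=m}^{j-1}\E_0[(\gen\widetilde Q_j)\Theta_l].
\]
By \eqref{gauss}, \eqref{dirichlet} and \eqref{sizes}, the first term and the last sum together are at most $C\sum_{l=m}^{j}\sqrt{d_l}$ in absolute value. In the middle sum we split according to whether $|\widetilde Q_j|\le2^j\log n$. By \eqref{gauss} and \eqref{sizes},
\[
|\E_0[\widetilde Q_jR_l]|\le C2^{j-l}\bigl(d_l\log n+n^{-1}\bigr).
\]
Sum first over $m$ with $l-m$ fixed, and then over $l-m\in\{0,\dots,W\}$. Since $\sum d_l\le4$, any $n$ of the numbers $\sqrt{d_l}$ have sum at most $2\sqrt n$. We obtain
\begin{equation}\label{upper}
\Sigma\le CW\sqrt n+C2^W\log n\le Cn^{1/2+3\varepsilon}.
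\end{equation}

\emph{Step 4: conclusion.} As $\kappa\le C\sqrt n$, the bounds \eqref{lower} and \eqref{upper} give
\[
\alpha\le\alpha^*:=C\kappa^{-1}n^{-1/2+3\varepsilon}.
\]
Changing $\lambda$ translates $\sigma$. So the measure $\sigma_0$ belonging to $\lambda=0$ gives mass at most $\alpha^*$ to every interval of length $2/T$. We finish with the quantitative form of Wiener's lemma (cf. \cite{L96}):
\begin{align*}
\frac1T\int_0^T|F(k,t)|^2dt&\le\frac eT\int_\R e^{-t^2/T^2}|F(k,t)|^2dt\\
&=e\sqrt\pi\iint e^{-T^2(\xi-\xi')^2/4}\sigma_0(d\xi)\,\sigma_0(d\xi')\le C\alpha^* .
\end{align*}
Since $\varepsilon$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{escape}]
Let $s=(\log T)^{1/2-\varepsilon}$. There is a nonnegative function that is at least $1$ on the unit ball and has a bounded Fourier transform supported in the unit ball. Rescaling it gives Esseen's inequality
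\[
\sup_x\Prob_0(|X(t)-x|\le s)\le Cs^2\int_{|k|\le1/s}|F(k,t)|\,dk .
\]
Average over $t\in[0,T]$, and use the Cauchy--Schwarz inequality and Theorem \ref{main} with $\varepsilon/2$. The result is at most
\[
C\bigl(s(\log T)^{-1/2+\varepsilon/2}\bigr)^{1/2}=C(\log T)^{-\varepsilon/4}.
\]
Consequently $\Prob_0(\sup_{t\ge0}|X(t)|\le K)=0$ for every $K$. By \eqref{palm} the same holds for all disks of the gas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{msd}]
Let $n=\lfloor\log_2T\rfloor$, $V=\e\cdot v_0$ and $\widetilde Q=\sum_{n/2\le j\le n}\widetilde Q_j$. Use stationarity and Proposition \ref{boost} with $H(y)=y$ and $\tau=2^{2j/3}$. For large $T$ this gives
\[
\E_0[\widetilde Q_jV]=\E_0\bigl[Q_j\,(Y(0)-Y(-1))\bigr]\ge1/2,
\]
so $\E_0[\widetilde QV]\ge n/4$. By \eqref{gauss} and \eqref{dirichlet},
\[
T^{-2}\|\widetilde Q\|_2^2+\|\gen\widetilde Q\|_2^2\le Cn .
\]
Let $\mu$ be the spectral measure of $-i\gen$ in $V$. The Cauchy--Schwarz inequality for the positive operator $T^{-2}-\gen^2$ gives
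\[
\frac{n^2}{16}\le Cn\int\frac{\mu(d\xi)}{T^{-2}+\xi^2}.
\]
Finally,
\[
\frac1T\int_0^T\E_0Y(t)^2dt=\int\frac2{\xi^2}\Bigl(1-\frac{\sin T\xi}{T\xi}\Bigr)\mu(d\xi)\ge c\int\frac{\mu(d\xi)}{T^{-2}+\xi^2}\ge cn .\qedhere
\]
\end{proof}

\section{Remarks}
\begin{enumerate}
\item In a planar harmonic crystal the displacement of an atom is Gaussian with variance of order $\log t$. Our exponents are thus the ones that the Mermin--Wagner mechanism predicts. We do not claim that they describe the true motion of hard disks, which in the fluid phase is expected to be slightly faster than diffusive (\cite{AW70}).
\item The theorems concern time averages. They show that $F(k,t)\to0$ along a set of times of density one for each $k\ne0$. Convergence along all times is not proved.
\item We prove that a disk leaves its place, not that it leaves its neighbors. Whether two disks that start next to each other must separate remains open.
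\item The dimension enters through \eqref{gauss} and \eqref{dirichlet}. In three dimensions the scale $\ell$ contributes only $1/\ell$ to the variance. The sum over dyadic scales then converges, and the argument says nothing about localization.
\end{enumerate}

\appendix
\section{Proof of the two elementary lemmas}

\subsection{Large speeds}

\begin{proof}[Proof of Lemma \ref{speed}]
On the event in question one of three things happens:
\begin{itemize}
\item a disk in $B$ has speed above $u$ at time $0$;
\item a disk with such a speed enters $B$;
\item a disk in $\overline B$ has a collision whose incoming velocities satisfy $|v|^2+|v'|^2>u^2$.
\end{itemize}
Reflections at walls do not change speeds. The first case has probability at most $CR^2e^{-u^2/2}$.

For the third, take a time grid of mesh $s\le1$. At each grid time count the pairs with one center within distance $1$ of $B$, with $|v|^2+|v'|^2>u^2$, and with $1\le|q-q'|\le1+s|v-v'|$. By stationarity and the bound on the pair correlation function, the expected count is at most $CsR^2e^{-u^2/4}$. Every collision of the stated kind is counted at the preceding grid time once $s$ is small. Summing over the grid and applying Fatou's lemma bounds the expected number of such collisions by $CR^3e^{-u^2/4}$.

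The second case is treated in the same way, by counting the disks with $|v|>u$ within distance $s|v|$ of $\partial B$.
\end{proof}

\subsection{Tracing a disagreement}

\begin{proof}[Proof of Lemma \ref{disagree}]
Let $B'=B(y,R-2)$. At time $0$ mark all disks outside $B'$, in both motions. An unmarked disk becomes marked, in both motions, as soon as it leaves $B'$ or collides with a marked disk in either motion. Induction over the finitely many collisions shows that a disk has the same trajectory in both motions until it is marked. So the disk in the statement is marked by time $t$.

Follow this disk backward from time $t$, in the motion concerned. On reaching the collision at which it was marked, switch to the marked disk that hit it, in the motion where that collision occurred, and continue. Stop as soon as the disk being followed is outside $B'$. This happens after finitely many switches, since the disks in $B'$ are unmarked at time $0$.

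Read forward in time, we have disks $i_0,\dots,i_p$ and times $t_0\le t_1\le\dots\le t_{p+1}=t$. The disk $i_a$ is followed during $[t_a,t_{a+1}]$ and is then within distance $1$ of $B'$. For $a\ge1$ it touches $i_{a-1}$ at time $t_a$ and is unmarked before $t_a$. In a time $h$ such a disk moves at most $2uh=\eta/2$, and so remains in $B$.

For each $n$ from $\lfloor t_0/h\rfloor$ to $\lfloor t/h\rfloor$, record in order the positions at time $nh$ of the disks $i_a$ with $a\ge1$ and $t_a\in[nh,(n+1)h)$. If there is no such disk, record the position at time $nh$ of the disk being followed.

When several points are recorded for the same $n$, they belong to disks not marked before $nh$. They are therefore centers in the first motion. Consecutive ones are at distance at most $1+\eta$, because the two disks touch within time $h$ in one of the motions. The last point recorded for $n$ and the first point recorded for $n+1$ are at distance at most $\eta/2+1+\eta\le2$.

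The recorded points thus form a chain of the first motion in $B$. Its first point is at distance at least $R-4$ from $y$, and its last point at distance at most $R-s+1$. Its span is at least $s-5$.
\end{proof}

\end{document}
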